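\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ep}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\numberwithin{equation}{section}

\title{\bf Unduloids and the isoperimetric problem in a slab}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the isoperimetric problem between two parallel hyperplanes of $\R^9$, the dimension left open by Pedrosa and Ritor\'e in 1999: the solutions are half-balls and cylinders. We also show that the stable unduloids in a slab of $\R^{n+1}$, $n\geq 8$, form a single interval, on which the enclosed volume is monotone. This yields a classification of the isoperimetric regions of a slab, including uniqueness, in all the remaining dimensions. The proofs rest on an exact formula for the period of the unduloids, obtained by integration over the phase space of rotational hypersurfaces.
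\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{Mathematics Subject Classification: 53A10, 49Q20, 53C42, 34C25}}

\section{Introduction}

The subject of this paper is the isoperimetric problem in the slab $\cS=\R^n\times[0,1]\subset\R^{n+1}$, $n\geq 2$. Specifically, among the regions $\Omega\subset\cS$ of a given volume, we look for those that minimize the area of $\Sigma=\partial\Omega\cap{\rm int}\,\cS$. The hypersurface $\Sigma$ then has constant mean curvature and meets the walls of $\cS$ orthogonally. It is also \emph{stable}, which means that
\begin{equation}\label{stab}
Q(f):=\int_\Sigma |\nabla f|^2-|\sigma|^2f^2\geq 0\qquad\text{whenever}\qquad \int_\Sigma f=0,
\end{equation}
where $\sigma$ is the second fundamental form. Symmetrization leaves three candidates for $\Sigma$: half-spheres, cylinders, and half-periods of Delaunay unduloids. The problem is to decide which unduloids, if any, occur.

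For $n=2$, Athanassenas \cite{At} and Vogel \cite{Vo} showed that unduloids are unstable. Pedrosa and Ritor\'e \cite{PR} proved that unduloids are never isoperimetric for $n\leq 7$, while some of them are for $n\geq 9$. They left open the case $n=8$, that is, the slab of $\R^9$; see also the survey \cite{Ro} and the book \cite{Ri}. As far as we know, this case has remained unsettled, and so has the uniqueness of the isoperimetric unduloid of a given volume for $n\geq 9$.

The stability of unduloids has been studied in its own right, partly because of its analogy with the stability of black strings \cite{MM}. Unduloids close to a cylinder are unstable for $n\leq 10$ and stable for $n\geq 11$, by work of Hartley \cite{Ha} and of Li, Xia and Xiong \cite{LXX}. Away from the cylinder, Koiso and Miyamoto \cite{KM} found a stability diagram with the help of numerical computations. It contains stable unduloids for $n=8$, so the slab of $\R^9$ cannot be treated by a stability argument alone.

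Our aim is to settle these questions. We start from the phase space description of rotational hypersurfaces given by Bueno, G\'alvez and Mira \cite{BGM}. There, unduloids are the closed orbits of a planar autonomous system, and they fill the region between an equilibrium (the cylinder) and the orbit of the sphere. The period of a single orbit is a hyperelliptic integral whose genus grows with $n$. We will integrate instead over the whole region filled by the closed orbits, where the variables separate. In this way, the Mellin transform of the period turns out to be a quotient of Gamma functions, and the questions above reduce to estimates for one elementary function. The only numerical inputs are a few values of elementary functions, which are displayed in the text.

The paper is organized as follows. In Section \ref{sec:phase} we carry out the phase space analysis, express stability in terms of the period, and compute its Mellin transform (Proposition \ref{mellin}). In Section \ref{sec:neck} we use this formula to control the unduloids with a small neck.

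In Section \ref{sec:stable} we prove that, for every $n\geq 8$, the stable unduloids form one interval of the Delaunay family, and that this interval reaches the cylinder exactly when $n\geq 11$ (Theorem \ref{thstab}). This confirms the diagram of \cite{KM}.

Section \ref{sec:iso} contains the isoperimetric results. We show in Theorem \ref{th8} that \emph{the isoperimetric regions of the slab of $\R^9$ are half-balls and cylinders}, with an explicit transition volume. For $n\geq 9$ we show in Theorem \ref{th9} that, as the volume grows, the solutions are first half-balls, then unduloids, and then cylinders. They are unique except at two volumes if $n=9,10$, and except at one volume if $n\geq 11$.

That period integrals of trinomials have Mellin transforms of Gamma type is a classical phenomenon. The exponential representation of Gamma quotients in Corollary \ref{conv} comes from the theory of infinitely divisible laws; see e.g. \cite{KP}.

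\section{Phase space analysis of unduloids}\label{sec:phase}

Consider a rotational hypersurface of $\R^{n+1}$ with mean curvature (the average of the principal curvatures) equal to $1$. Let $(x(t),z(t))$ be its profile curve, parametrized by arc-length, where $x$ is the distance to the axis and $z'>0$. Put $y=x'$ and $c=z'=\sqrt{1-y^2}$. As in \cite[Section 2]{BGM}, we have the autonomous system
\begin{equation}\label{sys}
x'=y,\qquad y'=(n-1)\frac{1-y^2}{x}-n\sqrt{1-y^2}.
\end{equation}
It has the equilibrium $e_0=(\frac{n-1}{n},0)$ and the classical first integral (see \cite{HY})
$$\cF(x,y)=x^{n-1}\sqrt{1-y^2}-x^n .$$
The set $\{\cF>0\}$ is the half-disk $\cW=\{x>0,\ x^2+y^2<1\}$, whose boundary arc is the orbit of the unit sphere. The maximum of $\cF$ is $F_0=\cF(e_0)=(n-1)^{n-1}/n^n$. The level sets $\{\cF=F\}$, $0<F<F_0$, are closed orbits around $e_0$, and they correspond to the unduloids. We will use three parameters for this family,
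$$F,\qquad \tau=\log(F_0/F)\in(0,\infty),\qquad \ep=F^{\delta},\qquad\text{where }\ \delta:=\frac{1}{n-1}.$$
Subscripts $F,\tau,\ep$ denote derivatives.

Integrating over the half of the orbit $\{\cF=F\}$ that lies in $y\geq 0$, we define
$$L=\int c\,dt,\qquad A=\int x^{n-1}dt,\qquad V=\int x^nc\,dt,\qquad W=\int x^{n-1}y^2\,dt .$$
A half-period of the unduloid has height $L$ and area $n\omega_nA$, and it encloses the volume $\omega_nV$, where $\omega_n$ is the volume of the unit ball of $\R^n$. Let $\Sigma_\tau\subset\cS$ be this half-period, rescaled to have height one. It has mean curvature $L$, area $n\omega_n A/L^n$, and enclosed volume $\omega_n v(\tau)$, where
$$v(\tau):=V/L^{n+1}.$$
Linearizing \eqref{sys} at $e_0$, we see that $L\to L_0:=\pi\sqrt{n-1}/n$ as $\tau\to 0$. So the family extends continuously to the cylinder $\Sigma_0$ of radius $\sqrt{n-1}/\pi$. This is the Plateau--Rayleigh radius: thinner cylinders in $\cS$ are unstable.

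\begin{lem}\label{ident}
We have
\begin{equation}\label{AV}
W_F=-L,\qquad V=nW+(n-1)FL,\qquad A=(n+1)W+nFL .
\end{equation}
Moreover, if $N:=(n+1)W+(n-1)FL$, then
\begin{equation}\label{theta}
v_\tau=\frac{F}{L^n}\,(1-\Theta),\qquad\text{where }\ \Theta:=\frac{nL_\tau N}{FL^2}.
\end{equation}
\end{lem}

\begin{proof}
Since $dx=y\,dt$, we have
\begin{equation}\label{Warea}
W=\iint_{\{\cF>F,\ y>0\}}x^{n-1}\,dx\,dy .
\end{equation}
As $|\partial_y\cF|=x^{n-1}y/c$, this gives $W_F=-L$. From $y^2+c^2=1$ and $x^{n-1}c=x^n+F$ we get $A=W+V+FL$. By \eqref{sys},
$$(x^ny)'=nx^{n-1}y^2+(n-1)x^{n-1}c^2-nx^nc .$$
Integration gives $nW+(n-1)(V+FL)-nV=0$, and \eqref{AV} follows. Finally, \eqref{AV} implies $V_FL-(n+1)VL_F=-L^2-nL_FN$, which is \eqref{theta}.
\end{proof}

The next criterion is known (see \cite{Vo,Ko,KM}); we include a proof in our notation.

\begin{pro}\label{crit}
For $\tau>0$, $\Sigma_\tau$ is stable if and only if $\Theta(\tau)\geq 1$.
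\end{pro}

\begin{proof}
Decompose $f$ in \eqref{stab} into spherical harmonics. Horizontal translations give Jacobi fields of degree one whose radial factor $c$ is positive and satisfies the Neumann condition. Hence $Q\geq0$ on all modes of positive degree, and we may restrict to rotational functions. On these, $Q$ is the form of a regular Sturm--Liouville problem with Neumann conditions. Let $\lambda_1<\lambda_2$ be its first eigenvalues. Since $Q(1)<0$, we have $\lambda_1<0$.

Write the unduloid of mean curvature $1$ as $x=u(z,F)$, $0\leq z\leq L$, with $u$ maximal at $z=0$. The Jacobi field $f=c\,u_F$ satisfies $f_z(0)=0$. It also satisfies $f(0)<0<f(L)$, because the extreme radii are the two roots of $x^{n-1}-x^n=F$. The Jacobi field $y$ vanishes only at the endpoints, so $f$ has exactly one zero, by Sturm's separation theorem. Hence $\lambda_2$ has the sign of $f_z(L)/f(L)$, by Sturm's oscillation theorem. Differentiating $u_z(L(F),F)=0$ we get $f_z(L)=-u_{zz}(L)L_F$, where $u_{zz}(L)>0$. Thus $\lambda_2$ has the sign of $L_\tau$.

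Let $f_0$ be the outward normal velocity of the family $\Sigma_\tau$. It satisfies the Neumann condition, and
$$\int f_0=\omega_nv_\tau,\qquad Q(f_0,\phi)=nL_\tau\int \phi\quad\text{ for all }\phi .$$
If $L_\tau<0$, then $\lambda_2<0$ and $\Sigma_\tau$ is unstable. If $L_\tau=0$, then $f_0$ is in the kernel of $Q$, and it has positive mean by \eqref{theta}. So some function $1-bf_0$ has mean zero and $Q(1-bf_0)=Q(1)<0$. In both cases $\Theta\leq 0$.

If $L_\tau>0$, then $Q$ is nondegenerate of index one, and the functions of mean zero form the $Q$-orthogonal complement of $f_0$. So $\Sigma_\tau$ is stable if and only if $Q(f_0)\leq 0$. This is equivalent to $v_\tau\leq 0$, i.e. to $\Theta\geq 1$.
\end{proof}

We now integrate over all the closed orbits at once.

\begin{pro}\label{mellin}
For ${\rm Re}\,s>0$,
\begin{equation}\label{M}
M(s):=\int_0^{F_0}F^{s-1}L\,dF=\frac{\pi}{2}\,2^{-ns}\,\frac{\Gamma((n-1)s+1)\,\Gamma(s)}{\Gamma\left(\frac{ns+1}{2}\right)\Gamma\left(\frac{ns+3}{2}\right)} .
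\end{equation}
\end{pro}

\begin{proof}
By \eqref{Warea} and $W_F=-L$, $M(s)$ is the integral of $\cF^{s-1}x^{n-1}$ over $\cW\cap\{y>0\}$. Put $x=\rho\sqrt{1-y^2}$. Then $\cF=(1-y^2)^{n/2}\rho^{n-1}(1-\rho)$, and so
$$M(s)=\int_0^1(1-y^2)^{ns/2}dy\ \int_0^1\rho^{(n-1)s}(1-\rho)^{s-1}d\rho .$$
These are two Beta integrals, and the duplication formula for $\Gamma(ns+1)$ gives \eqref{M}.
\end{proof}

Define the function
\begin{equation}\label{K}
K(\tau)=\frac1\tau\left(\frac{1}{e^{\tau}-1}+\frac{1}{e^{\delta\tau}-1}-\frac{1}{\sinh(\tau/n)}+e^{-\tau/n}\right).
\end{equation}
It is smooth and bounded on $[0,\infty)$, and Taylor expansion gives
\begin{equation}\label{K0}
K(0)=\frac{n^2-10n+10}{12n(n-1)},\qquad K'(0)=\frac{1}{2n^2}.
\end{equation}
We write $*$ for convolution on $[0,\infty)$, and we set $\ell=L/L_0$ and $m=\ell_\tau$.

\begin{cor}\label{conv}
As functions of $\tau$,
\begin{equation}\label{series}
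m=\sum_{j\geq1}\frac{K^{*j}}{j!},\qquad\quad \tau m=\tau K+(\tau K)*m .
\end{equation}
\end{cor}

\begin{proof}
The Laplace transform of $\ell(\tau)$ is $F_0^{-s}M(s)/L_0$. Write it as $e^{\Phi(s)}/s$ for $s>0$. Since $\ell(0)=1$, we have $\Phi(s)\to0$ as $s\to\infty$. For $a,b>0$,
$$\frac{d^2}{ds^2}\log\Gamma(as+b)=\int_0^\infty\frac{\tau\,e^{-b\tau/a}}{1-e^{-\tau/a}}\,e^{-s\tau}d\tau .$$
Applying this to \eqref{M}, we find $\Phi''=\int_0^\infty\tau^2Ke^{-s\tau}d\tau$. Hence $\Phi$ is the Laplace transform of $K$. The two identities in \eqref{series} are the inverse transforms of $e^\Phi-1=\sum_{j\geq1}\Phi^j/j!$ and of $(e^\Phi)'=\Phi'e^\Phi$.
\end{proof}

\section{Unduloids with a small neck}\label{sec:neck}

Throughout this section $n\geq 8$, so that $\delta\leq 1/7$. The parameter $\ep$ is asymptotic to the radius of the neck as $\ep\to 0$. We study the range $\ep\leq1/4$, that is,
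$$\tau\geq\tau_1:=\log(4^{n-1}F_0).$$
Let
$$J(p)=\int_0^{\pi/2}\cos^p\theta\,d\theta=\frac{\sqrt\pi\,\Gamma(\frac{p+1}{2})}{2\,\Gamma(\frac p2+1)} .$$
Recall that $J$ is decreasing, that $(p+1)J(p)J(p+1)=\pi/2$, and that $J(p)\leq\sqrt{\pi/(2p)}$ for $p\geq 1$.

\begin{lem}\label{concave}
As $\ep\to0$ we have $L\to1$ and $L_\ep\to L_1\in(0,0.27)$. Moreover, $L_{\ep\ep}<-0.13$ for $0<\ep\leq 1/4$.
\end{lem}

\begin{proof}
The reflection and duplication formulas turn \eqref{M} into $M(-\delta w)=\frac\pi4\,g(w)T(w)$, where
\begin{align*}
g(w)&=\frac{2w\,J(w+\delta w)}{w+\delta w-1}\cdot\frac{\Gamma(w+\delta w+1)}{\Gamma(w+1)\Gamma(\delta w+1)},\\
T(w)&=\cot\frac{\pi w}{2}\cot\frac{\pi\delta w}{2}+\tan\frac{\pi w}{2}\tan\frac{\pi\delta w}{2}-2 .
\end{align*}
By Stirling's formula, $g(w)=O(|w|^{-1}F_0^{-\delta\,{\rm Re}\,w})$ as $|w|\to\infty$ in ${\rm Re}\,w\geq-1$. Also, $T$ is bounded away from the integers. Since $\ep<F_0^\delta$, Jordan's lemma shows that the Mellin inversion integral for $L$ equals the sum of the residues at $w=0,1,2,\dots$ Thus $L=1+\sum_{j\geq1}R_j$, where
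\begin{equation}\label{Rj}
R_j=\frac\delta2\,g(j)\tan\Big(\frac{\pi\delta j}{2}\Big)\ep^j\quad(j\text{ odd}),\qquad
R_j=-\frac\delta2\,g(j)\cot\Big(\frac{\pi\delta j}{2}\Big)\ep^j\quad(j\text{ even}),
\end{equation}
unless $\delta j$ is an integer with the same parity as $j$. In that case $j\geq7$, the pole is double, and
\begin{equation}\label{Rj2}
R_j=-\frac1\pi\,\frac{d}{dw}\Big|_{w=j}\big(g(w)\ep^w\big).
\end{equation}
The series converges geometrically and can be differentiated term by term. In particular, $L_1=(1+\delta)J(1+\delta)\tan(\pi\delta/2)\leq\frac87\tan\frac{\pi}{14}<0.27$.

We estimate the terms of $L_{\ep\ep}$. With $q=\delta j$, the Gamma quotient in $g(j)$ equals $\prod_{i=1}^j(1+q/i)$. Hence
\begin{align*}
g(2)&=\pi/J(1+2\delta)\geq\pi,\\
g(3)&=(1+3\delta)(3+3\delta)J(3+3\delta)<3.27,\\
g(5)&=\tfrac52(1+5\delta)(1+\tf52\delta)(1+\tfrac53\delta)(1+\delta)J(5+5\delta)<4.39,
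\end{align*}
where we used $\delta\leq 1/7$, $J(3)=2/3$ and $J(5)=8/15$. So, for $\ep\leq1/4$,
\begin{align*}
(R_2)_{\ep\ep}&\leq-\tfrac\pi7\cot\tfrac\pi7<-0.931,\\
(R_3)_{\ep\ep}&\leq\tfrac64\cdot\tfrac{3.27}{14}\tan\tfrac{3\pi}{14}<0.280,\\
(R_5)_{\ep\ep}&\leq\tfrac{20}{64}\cdot\tfrac{4.39}{14}\tan\tfrac{5\pi}{14}<0.204 .
\end{align*}
The terms $(R_4)_{\ep\ep}$ and $(R_6)_{\ep\ep}$ are negative.

For the remaining terms put $h(w)=w(w-1)g(w)$. If $\Psi=\Gamma'/\Gamma$ and $p=w+\delta w$, then
$$\frac{h'}{h}=\frac2w+\frac{\delta}{(w-1)(p-1)}+\big[\Psi(p+1)-\Psi(w+1)\big]+\delta\big[\Psi(p+1)-\Psi(\delta w+1)\big]+(1+\delta)\frac{J'(p)}{J(p)} .$$
Since $0<\Psi'(t+\frac12)<1/t$, the two brackets lie in $(0,\delta)$ and $(0,\log n)$ respectively, and the last term lies in $(-\frac{1}{2w},0)$. Thus $0<h'/h<1$ for $w\geq7$.

The trigonometric factors in \eqref{Rj} have absolute value at most $\cot(\pi\delta/2)\leq 2/(\pi\delta)$. Therefore, in both cases \eqref{Rj} and \eqref{Rj2},
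$$|(R_j)_{\ep\ep}|\leq\frac{|\log\ep|}{\pi}\,h(j)\,\ep^{j-2}\leq\frac{\log4}{\pi}\,h(j)\,4^{2-j}\qquad(j\geq7).$$
The Gamma quotient in $g(j)$ increases with $\delta$. For $\delta=1/7$, Stirling's formula with its positive decreasing remainder bounds it by $\sqrt{8/(2\pi j)}\,(8^{8/7}/7)^j$. As $8^{8/7}/7<1.54$, we get $h(j)\leq\sqrt8\,j\,(1.54)^j$. Hence
$$\sum_{j\geq7}|(R_j)_{\ep\ep}|\leq\frac{16\sqrt8\,\log4}{\pi}\sum_{j\geq7}j\,(0.385)^j<0.311 .$$
Altogether, $L_{\ep\ep}<-0.931+0.280+0.204+0.311<-0.13$.
\end{proof}

\begin{pro}\label{tail}
If $\Theta(\tau_1)<1$, then $\Theta<1$ on $[\tau_1,\infty)$. If $\Theta(\tau_1)>1$, then there is $\tau_+>\tau_1$ such that $\Theta>1$ on $[\tau_1,\tau_+)$ and $\Theta<1$ on $(\tau_+,\infty)$.
\end{pro}

\begin{proof}
Since $L_\tau=-\delta\ep L_\ep$, the function $\Theta-1$ has the sign of
$$D=-L_\ep-P,\qquad\text{where }\ P:=\frac{(n-1)\,\ep^{n-2}L^2}{nN}.$$
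We have $D\to-L_1<0$ as $\ep\to0$. So it suffices to show that $D_\ep>0$ at every zero of $D$ in $(0,1/4]$.

At such a zero $L_\ep=-P$, and \eqref{AV} gives
$$-\frac{N_\ep}{N}=\frac{(n-1)FL}{N}\Big(\frac2\ep+\frac PL\Big)\leq\frac2\ep+\frac PL .$$
Therefore
$$\frac{P_\ep}{P}=\frac{n-2}{\ep}-\frac{2P}{L}-\frac{N_\ep}{N}\leq\frac n\ep .$$
By Lemma \ref{concave}, $L<1.07$ on $(0,1/4]$. At $F=0$ we have $W=\int_0^1x^{n-1}\sqrt{1-x^2}\,dx\geq\frac{1}{n(n+1)}$. Hence
$$N\geq(n+1)W\geq\frac1n-1.07\,(n+1)\,4^{1-n}\geq\frac{0.99}{n}.$$
It follows that $P_\ep\leq(n-1)\ep^{n-3}L^2/N\leq1.16\,n(n-1)\,4^{3-n}<0.07$. So $D_\ep>0.13-0.07>0$.
\end{proof}

\section{Classification: the stable unduloids}\label{sec:stable}

In this section we combine Proposition \ref{tail} with the convolution formula \eqref{series}, which is effective for $\tau\leq\tau_1$, to prove the following result.

\begin{teo}\label{thstab}
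Let $n\geq8$. There exist $0\leq\tau_-<\tau_+<\infty$ such that the unduloid $\Sigma_\tau$, $\tau>0$, is stable if and only if $\tau_-\leq\tau\leq\tau_+$. The enclosed volume is strictly decreasing on $[\tau_-,\tau_+]$, and strictly increasing on $[0,\tau_-]$ and on $[\tau_+,\infty)$. Moreover, $\tau_-=0$ if and only if $n\geq11$.
\end{teo}

We first relate $\Theta$ to $m$. Put
$$Y=\frac{W}{FL}=\frac{1}{\ell(\tau)}\int_0^\tau e^{\tau-t}\ell(t)\,dt .$$
Then $Y_\tau=1+Y(1-m/\ell)$, and
\begin{equation}\label{thm}
\Theta=n\,\frac m\ell\,\big(n-1+(n+1)Y\big),\qquad \Theta(0)=n(n-1)K(0)=\frac{n^2-10n+10}{12}.
\end{equation}
Logarithmic differentiation shows that, wherever $0<m\leq\ell/12$,
\begin{equation}\label{logder}
\frac{m'}{m}+\frac56\ \leq\ \frac{\Theta'}{\Theta}\ \leq\ \frac{m'}{m}+1+\frac{2}{n-1+(n+1)Y}.
\end{equation}

To estimate $K$, we rewrite \eqref{K} as
\begin{equation}\label{Kdec}
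K(\tau)=\psi(\tau)+\delta\,\psi(\delta\tau)+\frac{\chi(\tau/n)-E(\tau/n)}{n},
\end{equation}
where
\begin{gather*}
\psi(t)=\frac1t\Big(\frac{1}{e^t-1}-\frac1t+\frac12\Big)=\sum_{j\geq1}\frac{2}{t^2+4\pi^2j^2},\qquad E(t)=\int_0^1e^{-tu}\,du,\\
\chi(t)=\frac1t\Big(\frac1t-\frac{1}{\sinh t}\Big)=\frac16-\frac{7t^2}{360}+\frac{31t^4}{15120}-\cdots
\end{gather*}
We will use the following elementary facts.
\begin{enumerate}
\item[(a)] $\psi\leq\frac1{12}$ and $\psi'\geq-\frac{t}{360}$. For $t\leq7$, the terms with $j\geq2$ of the series for $\psi$ are concave, and so
$$\psi''(t)\leq\gamma(t):=\frac{4(3t^2-4\pi^2)}{(t^2+4\pi^2)^3}.$$
The function $\gamma$ is negative on $[0,1]$, increases on $[0,2\pi]$, and has maximum $\gamma(2\pi)<0.000642$.
\item[(b)] By their alternating Taylor series, $(t\psi)'\geq\frac1{12}-\frac{t^2}{240}\geq\frac1{14}$ and $\chi\leq\frac16$ on $[0,\frac32]$, while $-\frac{7}{180}\leq\chi''<0$ on $[0,1]$.
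\item[(c)] $-E'\geq\frac12-\frac t3$ and, by Jensen's inequality, $\frac13e^{-3t/4}\leq E''\leq\frac13$.
\end{enumerate}
Note also that $\delta\tau_1<\log 4$. Since $(1-1/n)^{n-1}<0.4$ for $n\geq8$, we have
\begin{equation}\label{tau1}
\tau_1<n\log4-\log(10n).
\end{equation}

\begin{lem}\label{lem9}
Let $n\geq9$. Then $\Theta$ is strictly increasing on $[0,\frac32]$, and $\Theta>1$ on $[\frac32,\tau_1]$.
\end{lem}

\begin{proof}
Put $\widetilde K=e^{5\tau/6}K$. We claim that
\begin{equation}\label{claim}
\widetilde K>0\ \text{ and }\ \widetilde K'>0\ \text{ on }[0,\tfrac32],\qquad\quad n(n-1)\widetilde K>1\ \text{ on }[\tfrac32,\tau_1].
\end{equation}
Assume this for the moment. On $[0,\tau_1]$ we have $E(\tau/n)\geq1/2$, so $K\leq1/12$ by \eqref{Kdec}. Then \eqref{series} gives $0<K\leq m\leq\ell/12$ on $[0,\tau_1]$. Integrating the first inequality in \eqref{logder}, we obtain
$$\Theta\geq n(n-1)\,e^{5\tau/6}m\geq n(n-1)\widetilde K .$$
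So $\Theta>1$ on $[\frac32,\tau_1]$. Moreover, $e^{5\tau/6}m=\sum_j\widetilde K^{*j}/j!$ has positive derivative on $[0,\frac32]$, since convolutions of positive increasing functions are increasing. By \eqref{logder}, $\Theta'>0$ there. It remains to prove \eqref{claim}.

\emph{The interval $[0,\frac32]$.} By \eqref{Kdec} and (a)--(c),
$$K'\geq-\frac{\tau}{359}+\frac{0.43}{n^2}>-0.0042+\frac{0.43}{n^2}.$$
For $n=9,10$ this is positive, and $K(0)>0$. For $n\geq11$ we have $K(0)>0.0159$, so $K>0.0096$ and $K'+\frac56K>0$.

\emph{The interval $[\frac32,4]$.} Let $b(t)=e^{-2t}/(1+e^{-t})$. A direct computation shows that $t(\psi+\chi-E)=b-\frac12$. So, by \eqref{Kdec} and (b),
\begin{equation}\label{lower}
\tau K\geq\tau\psi(\tau)+b(\tau/n)-\frac12+\frac{\tau}{14\,n(n-1)}\qquad\text{on }[0,\tau_1].
\end{equation}
As $b$ is decreasing,
$$K\geq K_*:=\psi(\tau)+\frac{b(\tau/9)-\frac12}{\tau}=\psi(\tau)+\frac19(\psi+\chi-E)(\tau/9).$$
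On $[0,4]$ we have $K_*''\leq\gamma(4)-e^{-1/3}/(3\cdot9^3)<0$. Since $K_*(\frac32)=0.00573\ldots$ and $K_*(4)=0.00478\ldots$, we get $K>0.004>e^{-5/4}/72$ on $[\frac32,4]$. This is enough.

\emph{The interval $[4,\tau_1]$.} Since $\tau\psi(\tau)>\frac12-\frac1\tau$, by \eqref{lower} it suffices to check that
\begin{equation}\label{enough}
\tau\,b(\tau/n)+\frac{\tau^2}{n(n-1)}\Big(\frac1{14}-e^{-5\tau/6}\Big)\geq1 .
\end{equation}
The second term is positive for $\tau\geq4$. The first one is log-concave in $\tau$, so on any interval it is bounded below by its values at the endpoints. At $\tau=4$ it is at least $4b(4/9)=1.0019\ldots$ For $n\geq10$, \eqref{tau1} gives $\tau_1<n\xi$ with $\xi$ as follows:
$$\begin{array}{c|ccc}
 & n=10 & 11\leq n\leq14 & n\geq15\\ \hline
\xi & 0.93 & 1.04 & \log4\\
\xi\,b(\xi) & 0.1038\ldots & 0.0959\ldots & 0.0693\ldots
\end{array}$$
In each case $n\xi b(\xi)>1$, and \eqref{enough} follows. For $n=9$ we have $\tau_1<8$. Since $7b(7/9)=1.012\ldots$, \eqref{enough} holds on $[4,7]$. On $[7,8]$ the first term is at least $8b(8/9)=0.958\ldots$, and the second one exceeds $0.046$. This proves \eqref{claim}.
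\end{proof}

For $n=8$ the function $K$ changes sign, but it is so small that $m$ is very close to $K$. In this case $\tau_1=6.68\ldots$

\begin{lem}\label{lem8}
Let $n=8$. Then:
\begin{enumerate}
\item There are $\tau_-\in(\frac32,3)$ and $\tau_+\in(\frac92,5.6)$ such that $\Theta>1$ on $(\tau_-,\tau_+)$, and $\Theta<1$ on $[0,\tau_-)\cup(\tau_+,\infty)$.
\item $L_\tau<0$ on $[0,\frac32]$, and $L\leq L_0$ on $[0,\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{K0}, $K(0)=-1/112$ and $K'(0)=1/128$. From \eqref{K},
\begin{gather*}
K(\tfrac32)=-0.000969\ldots,\qquad K(3)=0.001148\ldots,\qquad K(\tfrac92)=0.000533\ldots,\\
K'(3)=0.000179\ldots,\qquad K'(\tfrac92)=-0.000760\ldots
\end{gather*}
By (a)--(c), $K''\leq\gamma(\tau)-e^{-3\tau/32}/1536$ on $[0,6.7]$. On $[0,\frac92]$ this is less than $0.00040-0.00042$, so $K$ is concave there. On $[\frac92,6.7]$ it gives $K''\leq0.0003$.

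On this last interval $\gamma>0$, and so $\psi''(\tau)\geq-\sum_{j\geq2}4(2\pi j)^{-4}>-0.00022$. The other terms of \eqref{Kdec} contribute at least $-\frac{1}{360\cdot7^3}-(\frac13+\frac7{180})\frac{1}{8^3}>-0.00074$ to $K''$. Thus $K''\geq-0.001$ there. Writing $\tau=\frac92+d$, $0\leq d\leq2.2$, we obtain
\begin{equation}\label{Kd}
K'\leq-0.00076+0.0003\,d,\qquad K\leq0.000534-0.00076\,d+0.00015\,d^2,
\end{equation}
and also $|K|\leq0.00054+0.00077\,d+0.0005\,d^2$.

It follows that $|K|\leq0.009$ and $|K'|\leq0.008$ on $[0,6.7]$. By concavity, $K$ lies between its chord and $0$ on $[0,\frac32]$, and $|K|\leq0.00142$ on $[\frac32,\frac92]$. Hence
$$\int_0^{6.7}|K|\,d\tau\leq0.0075+0.0043+0.0049<0.017 .$$
We insert these bounds in \eqref{series}, using $(K^{*j})'=K(0)K^{*(j-1)}+K'*K^{*(j-1)}$ and $\sum_{j\geq2}0.017^{j-2}/j!<0.503$. On $[0,6.7]$ we get
\begin{equation}\label{err}
|m-K|<0.00008,\qquad |m'-K'|<0.00011,\qquad |\ell-1|<0.018 .
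\end{equation}
In particular $m<\ell/12$ and $Y\geq0.96\,(e^\tau-1)$ on this interval.

On $[0,3]$ we have $m'>K'(3)-0.00011>0$, and $m(\frac32)<0$. So $m<0$ on $[0,\frac32]$. By \eqref{logder}, $\Theta$ is strictly increasing on the part of $[0,3]$ where it is positive.

On $[3,\frac92]$, \eqref{thm} and \eqref{err} give $\Theta\geq66\,(K-0.00008)\,e^\tau$. The right-hand side is log-concave and exceeds $1.4$ at both endpoints. So $\Theta>1$ there.

On $[\frac92,6.7]$, \eqref{Kd} and \eqref{err} give
$$m'+1.01\,m\leq-0.000029-0.000467\,d+0.000152\,d^2<0 .$$
They also give $m<0$ for $d\geq1.1$, that is, on $[5.6,6.7]$. Hence $m$ changes sign exactly once on $[\frac92,6.7]$. Since $Y>85$ there, \eqref{logder} shows that $\Theta$ is strictly decreasing while it is positive. In particular $\Theta(\tau_1)<0$, and item 1 follows from Proposition \ref{tail}.

It remains to show that $\ell\leq1$. This is clear on $[0,\frac32]$. As $m(\tau_1)<0$, we have $L_\ep>0$ at $\ep=1/4$, and then on $(0,1/4]$ by Lemma \ref{concave}. So $m<0$ on $[5.6,\infty)$, and it suffices to consider $\tau\in[\frac32,5.6]$.

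On $[0,\frac32]$ the function $K$ is negative and lies below its tangent at $0$. So its integral over this interval is at most $-K(0)^2/(2K'(0))<-0.0051$. Next, $K\leq0.00115$ on $[\frac32,3]$, $K\leq0.00115+0.00018(\tau-3)$ on $[3,\frac92]$, and $K\leq0.00054$ on $[\frac92,5.6]$. By \eqref{err},
$$\ell(\tau)-1\leq-0.0051+0.00173+0.00193+0.0006+5.6\cdot0.00008<0 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thstab}]
By Proposition \ref{crit} and \eqref{theta}, we only need the sign of $\Theta-1$. For $n=8$ it is given by Lemma \ref{lem8}. For $n\geq9$, Lemma \ref{lem9} and Proposition \ref{tail} show that $\Theta-1$ is positive on $[\frac32,\tau_+)$, negative on $(\tau_+,\infty)$, and strictly increasing on $[0,\frac32]$. By \eqref{thm}, $\Theta(0)<1$ for $n=9,10$, and $\Theta(0)>1$ for $n\geq11$. So $\Theta-1$ has exactly one zero $\tau_-\in(0,\frac32)$ in the first case. In the second case it has no zero in $[0,\frac32]$, and we set $\tau_-=0$.
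\end{proof}

\section{The isoperimetric regions of a slab}\label{sec:iso}

We will use the following existence and symmetry result.

\begin{teo}[\cite{PR}]\label{thPR}
For every $n\geq2$ and every positive volume there is an isoperimetric region in $\cS$. Up to an isometry of $\cS$, any such region is a half-ball of radius at most $1$ centered on a wall, a solid cylinder orthogonal to the walls, or the region enclosed by some $\Sigma_\tau$, $\tau>0$.
\end{teo}

A half-ball of radius $R$ has volume $\omega_nJ(n+1)R^{n+1}$, and its area is $(n+1)/R$ times its volume. For a cylinder of radius $r$, the corresponding factor is $n/r$. So a half-ball has smaller area than the cylinder of the same volume if $R<R_n$, equal area if $R=R_n$, and larger area if $R>R_n$, where
\begin{equation}\label{Rn}
R_n=\frac{1}{J(n+1)}\Big(\frac{n}{n+1}\Big)^n .
\end{equation}

\begin{teo}\label{th8}
In the slab of $\R^9$, every unduloid $\Sigma_\tau$, $\tau>0$, has larger area than the cylinder that encloses the same volume. Consequently, if
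$$R_8=\frac{315}{128}\Big(\frac89\Big)^8=0.9591\ldots,$$
the isoperimetric regions of this slab are exactly the half-balls centered on a wall with radius at most $R_8$, and the solid cylinders with radius at least $\frac89R_8$.
\end{teo}

\begin{proof}
We work with the unduloid of mean curvature $1$ in the slab of height $L$. Put $X=W/L$, and let $\rho$ be the radius of the cylinder with the same volume. By \eqref{AV},
$$\rho^8=\frac VL=8X+7F,\qquad \frac AL=9X+8F .$$
Suppose that the area of the unduloid does not exceed that of the cylinder, i.e. that $A/L\leq\rho^7$. Subtracting the two identities, we get
\begin{equation}\label{contra}
X+F\leq\rho^7(1-\rho).
\end{equation}

Assume first that $\tau\leq3/2$. By Lemma \ref{lem8}, $L$ is strictly increasing as a function of $F$ on $[F,F_0]$. So $W=\int_F^{F_0}L\,dF>(F_0-F)L$, that is, $X+F>F_0$. This contradicts \eqref{contra}, because $F_0$ is the maximum of $\rho^7(1-\rho)$.

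Assume now that $\tau\geq3/2$. At $F=0$ we have $W=\int_0^1x^7\sqrt{1-x^2}\,dx=16/315$. By Lemma \ref{lem8}, $L\leq L_0=\pi\sqrt7/8$ for all $F$. Hence $W\geq16/315-L_0F$, and
\begin{equation}\label{XF}
X+F\geq\frac{16}{315\,L_0}>0.04888 .
\end{equation}
Also, $F\leq e^{-3/2}\,7^7/8^8<0.011$. Thus $\rho^8=8(X+F)-F>0.38>0.886^8$. The function $\rho^7(1-\rho)$ is decreasing for $\rho\geq7/8$, so \eqref{contra} yields
$$X+F<0.886^7\cdot0.114<0.04886 .$$
This contradicts \eqref{XF}, and proves the first assertion. The second one follows from Theorem \ref{thPR} and \eqref{Rn}, since $J(9)=128/315$ and $R_8<1$.
\end{proof}

Thus, together with \cite{PR}, unduloids solve the isoperimetric problem in a slab for some volume if and only if $n\geq9$. By Theorem \ref{thstab}, the slab of $\R^9$ does contain stable unduloids, although none of them is isoperimetric.

We finally describe the solutions in higher dimensions. Regions that differ by an isometry of $\cS$ are identified.

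\begin{teo}\label{th9}
Let $n\geq9$. There exist $0<v_1<v_2$ such that the isoperimetric regions of volume $\omega_nv$ in $\cS$ are the following.
\begin{enumerate}
\item For $v<v_1$, only the half-ball.
\item For $v=v_1$, the half-ball and the region enclosed by one unduloid.
\item For $v_1<v<v_2$, only the region enclosed by one unduloid.
\item For $v=v_2$ and $n=9,10$, the cylinder and the region enclosed by one unduloid. For $v=v_2$ and $n\geq11$, only the cylinder, whose radius is then $\sqrt{n-1}/\pi$.
\item For $v>v_2$, only the cylinder.
\end{enumerate}
In each case, the unduloid is the only stable $\Sigma_\tau$ that encloses the given volume.
\end{teo}

\begin{proof}
Let $n\omega_n\cI(v)$ be the least area for the volume $\omega_nv$. A horizontal dilation of ratio $t$ multiplies volumes by $t^n$, and areas by a factor between $t^{n-1}$ and $t^n$. So $\cI$ is continuous. If a minimizer at $v$ has mean curvature $H$, the same dilations and the first variation formula give
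\begin{equation}\label{dini}
\cI(v+d)\leq\cI(v)+Hd+o(d)\qquad\text{as }d\to0 .
\end{equation}
The quotient $Hv/\cI(v)$ equals $\frac{n}{n+1}$ for a half-ball and $\frac{n-1}{n}$ for a cylinder. For an unduloid it equals $V/A$, which lies strictly between these two numbers, by \eqref{AV}. By Theorem \ref{thPR} and \eqref{dini}, it follows that
$$p(v)=\cI(v)\,v^{-n/(n+1)}\ \text{ is nonincreasing},\qquad q(v)=\cI(v)\,v^{-(n-1)/n}\ \text{ is nondecreasing}.$$
Moreover, if some minimizer at $v$ is not a half-ball, then $p(v')<p(v)$ for all $v'>v$. If some minimizer at $v$ is not a cylinder, then $q(v')<q(v)$ for all $v'<v$.

Minimizers are stable, and by Theorem \ref{thstab} the volumes of the stable unduloids lie in a compact subinterval of $(0,\infty)$. So half-balls minimize for small volumes, and cylinders for large ones. Let $v_1$ be the largest $v$ for which a half-ball minimizes, and let $v_2$ be the smallest $v$ for which a cylinder does. These exist by continuity. Comparison with half-balls and cylinders shows that $p$ is constant on $(0,v_1]$ and that $q$ is constant on $[v_2,\infty)$. This proves items 1 and 5, and also that $v_1\leq v_2$.

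If $v_1=v_2$, then a half-ball of radius at most $1$ ties with a cylinder, and so $R_n\leq1$. But $R_n>1$ for $n\geq9$, as in \cite{PR}. Indeed,
$$J(10)=\tfrac{63\pi}{512}<\left(\tfrac{9}{10}\right)^9,\qquad J(11)=\tfrac{256}{693}<\left(\tfrac{10}{11}\right)^{10},$$
and $J(n+1)\leq J(12)=\frac{231\pi}{2048}<1/e$ for $n\geq11$. Hence $v_1<v_2$.

For $v_1<v<v_2$, every minimizer is bounded by a stable unduloid. By Theorem \ref{thstab}, $v(\tau)$ is injective on $[\tau_-,\tau_+]$, and item 3 follows. By compactness of $[\tau_-,\tau_+]$ and continuity, for each $i=1,2$ there is exactly one $\tau\in[\tau_-,\tau_+]$ with $v(\tau)=v_i$, and $\Sigma_\tau$ is minimizing. For $i=1$ we have $\tau>\tau_-$, since $v_1<v_2\leq v(\tau_-)$. This gives item 2. For $n=9,10$ we have $\tau_->0$, which gives item 4.

Finally, if $n\geq11$, then $\tau_-=0$ and so $v_2\leq v(0)$. On the other hand $v_2\geq v(0)$, because the cylinders thinner than $\Sigma_0$ are unstable. Thus $v_2=v(0)$, and the only minimizer for this volume is the cylinder $\Sigma_0$.
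\end{proof}

\end{document}
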